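\documentclass[a4paper,10pt]{article}

\usepackage{amssymb,amsfonts,amsmath,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ber}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\cqd}{\nopagebreak\hfill$\Box$\bigskip}

\begin{document}

\title{Periodic ground states for one-dimensional Lattice Systems with a general state space: genericity and the optimal bound for the period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

We study H\"older potentials for the shift on $M^{\N}$, where the state space $M$ is an arbitrary bounded complete metric space. We prove that for an open and dense set of potentials the maximizing probability exists, is unique, and is supported on a periodic orbit. For finite $M$ this is a theorem of Contreras. The general statement includes the $XY$ model, where the shift is not expansive and has infinite topological entropy, and it includes the full shift on countably many symbols.

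The result is quantitative. A perturbation of relative size $C\log N/N$ always produces a stable ground state of period at most $N$, with $C$ independent of $M$. Among bounds valid for every $M$, this order is optimal. For nearest-neighbor interactions it is enough to perturb the external field. The proof also shows that, for any continuous map of a bounded complete metric space, the existence of Lipschitz subactions by itself implies typical periodic optimization. As an application we obtain, on an open and dense set of potentials, selection at zero temperature and the low temperature behavior of pressure and entropy.

\section{Introduction}

Let $(M,d_M)$ be a non-empty complete metric space of finite diameter. The configuration space $\ber=M^{\N}$ carries the distance
\[d(x,y)=\sum_{n\geq 1}2^{-n}d_M(x_n,y_n),\]
and $\sigma$ is the left shift. Fix $0<\alpha\leq 1$. For $A:\ber\to\R$ put
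\[|A|_\alpha=\sup_{x\neq y}\frac{|A(x)-A(y)|}{d(x,y)^\alpha},\]
and let $H_\alpha$ be the Banach space of potentials with finite norm $\sup|A|+|A|_\alpha$. We write $\mathcal M_\sigma$ for the set of invariant Borel probabilities, and
\[m(A)=\sup_{\mu\in\mathcal M_\sigma}\int A\,d\mu .\]
A probability which attains this value is called a \emph{maximizing probability}, or a \emph{ground state}. The invariant probability on a periodic orbit $O$ is denoted by $\mu_O$. We say that $A$ is \emph{locked} at $O$ if, for some $\eta>0$,
\begin{equation}\label{locked}
\int A\,d\mu\leq \int A\,d\mu_O-\eta\int d(x,O)^\alpha\,d\mu(x)\qquad\text{for all }\mu\in\mathcal M_\sigma .
\end{equation}
This is an open condition, and it implies that $\mu_O$ is the only ground state of every potential close to $A$ (see Lemma \ref{robust}).

\bigskip

For compact $M$, the Thermodynamic Formalism of these systems was developed by Lopes, Mengue, Mohr and Souza \cite{LMMS}, following \cite{BCLMS}. They prove that, as the temperature goes to zero, Gibbs states accumulate only on ground states. They also observe that, for generic smooth nearest-neighbor potentials on the circle, the ground state can be approximated by periodic orbits. This leads to the basic question about the zero temperature picture: is the ground state of a typical potential \emph{itself} periodic?

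For hyperbolic systems the question goes back to Hunt and Ott \cite{HO}, Yuan and Hunt \cite{YH}, and Contreras, Lopes and Thieullen \cite{CLT} (see the survey \cite{Jen}). Contreras \cite{Con} answered it for expanding maps, and so for finite $M$. His theorem was extended to uniformly hyperbolic systems in \cite{HLMXZ}, to expanding Thurston maps in \cite{LZ}, and to sofic and other subshifts in \cite{HJXZ}, where there is also a subshift for which it fails. Probabilistic versions are proved in \cite{GSZ} and \cite{HKL}.

The proofs in \cite{Con} and \cite{HLMXZ} rely on a theorem of Bressaud and Quas \cite{BQ}: an invariant set is approximated by orbits of period at most $n$ with an error smaller than any power of $1/n$. This is false in $(S^1)^{\N}$, as one sees from the invariant set $\{x:x_{i+1}=x_i+\theta\text{ for all }i\}$ with $\theta$ Diophantine. When $M$ is a continuum, the closest result we know is due to Kajihara, Motonaga and Shinoda \cite{KMS}. For $M=[0,1]$ and smooth potentials of two coordinates satisfying a twist condition, they show that the typical ground state is a fixed point. For countable Markov shifts, a density result within a class of locally H\"older potentials is given in \cite{GG}.

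\bigskip

\textbf{Examples:} The following state spaces are covered by our results.

\begin{itemize}
\item $M=S^1$ is the $XY$ model, and $M=S^2$ is the Heisenberg chain. More generally, $M$ can be any compact metric space, of finite or infinite dimension.

\item $M=\N$, with the discrete metric, gives the full shift on countably many symbols with bounded H\"older potentials. Here a given potential may have no ground state at all.

\item $M=\{1,\dots,k\}$ gives the classical full shift. We obtain a new proof of the theorem of Contreras in this case, with a bound for the period which does not depend on $k$.
\end{itemize}

Our main result is Theorem \ref{main}: \emph{for every $M$, the locked potentials form an open and dense subset of $H_\alpha$. Moreover, if $|A|_\alpha\leq1$ and $N\geq3$, there is $B\in H_\alpha$ with
\[|B|_\alpha\leq C_\alpha\,\frac{\log N}{N}\]
such that $A+B$ is locked at an orbit of period at most $N$.} The constant depends only on $\alpha$. A related fact is due to Bousch \cite{Bou08}: for expanding maps, a maximizing orbit of period $N$ ceases to be maximizing after a suitable perturbation of size $O(1/N)$. That result does not control the new ground state.

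In section \ref{sec:entropy} we attach to each closed sequence of points in a metric space an entropy $\Psi$, integrated over all scales. It has two properties. First, it is a minimum of averages of uniformly Lipschitz functions. Second, every sequence of length $n>N$ can be cut at a pair of its points in such a way that the total entropy drops by at least a constant times $N/\log N$ times the distance between these points. The energy lost in the cut is only proportional to that distance.

In section \ref{sec:variational} we maximize energy \emph{minus} a small multiple of $\Psi$. The second property shows that the maximum is attained on a short sequence. The first one replaces $\Psi$ by a small Lipschitz external field.

In section \ref{sec:periodic} we pass to dynamics. Theorem \ref{general} says that, for any continuous map of a bounded complete metric space, a generic Lipschitz potential is either locked or has no Lipschitz subaction. No expansivity, shadowing or finiteness of entropy is assumed. We then prove Theorem \ref{main}, and its version for external fields (Theorem \ref{field}). Section \ref{sec:zero} contains the consequences for Gibbs states at low temperature. In section \ref{sec:optimal} we show that the order $\log N/N$ cannot be improved.

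Some ingredients are borrowed. Cutting an orbit at a close return is used in \cite{Con} and \cite{HLMXZ}, and a comparison of the statistics of the two pieces appears, in a probabilistic form, in \cite{HKL}. Locking by the distance to the orbit comes from \cite{YH} and \cite{BZ}. The entropy of a partition used below is that of Tsallis \cite{Ts}, and its integral over scales is analogous to Dudley's entropy integral. As far as we know, the functional $\Psi$ and its use as a penalty are new. We make no claim about density in $C^r$ topologies, or about prevalence.

\section{Entropy of a cycle}\label{sec:entropy}

In this section and in the next one there is no dynamics. Let $(X,d)$ be a metric space of diameter $D<\infty$. We fix an integer $N\geq3$ and set
\[q=\frac1{\log N}\in(0,1),\qquad K=300 .\]

A \emph{cycle} of length $n\geq1$ is a family $\gamma=(x_i)_{i\in\Z_n}$ of points of $X$, where $\Z_n=\Z/n\Z$. Repetitions are allowed. For $\phi:X\to\R$ and $W:X\times X\to\R$ we write
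\[\av{\phi}{\gamma}=\frac1n\sum_i\phi(x_i),\qquad \av{W}{\gamma}=\frac1n\sum_iW(x_i,x_{i+1}).\]

For $C\subset\Z_n$ let $p(C)=\#C/n$. The entropy of a partition $\PP$ of $\Z_n$ is
\[E(\PP)=1-\sum_{C\in\PP}p(C)^{1+q}\in[0,1].\]
Consider a vector of \emph{heights} $t=(t_i)\in[0,\infty)^{\Z_n}$ and a scale $r>0$. We call $\PP$ \emph{admissible} for $(\gamma,t,r)$ if
\[d(x_i,x_j)\leq r+t_i+t_j\quad\text{whenever $i$ and $j$ lie in the same cell of }\PP .\]
The partition into points is always admissible. Let $E_r(\gamma,t)$ be the least entropy of an admissible partition. As a function of $r$ it is a non-increasing step function, which vanishes for $r\geq D$.

\begin{definition}\label{defpsi}
The entropy of the cycle $\gamma$ is
\[\Psi(\gamma)=\inf_{t}\Big\{\frac Kn\sum_it_i+\int_0^\infty E_r(\gamma,t)\,dr\Big\}\in[0,D].\]
\end{definition}

A positive height lets a point join a cell from which it would otherwise be too far, at a price. This makes $\Psi$ insensitive to the motion of a small proportion of the points. The first lemma says that this option is rarely used.

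\begin{lemma}\label{heights}
The infimum in Definition \ref{defpsi} is attained. For any minimizer $t$, at most $2n/K$ of the heights are positive.
\end{lemma}

\noindent{\bf Proof:}
Suppose that $t'_i\geq t_i-\delta$ for all $i$, where $\delta\geq0$. A partition admissible for $(\gamma,t,r)$ is then admissible for $(\gamma,t',r+2\delta)$. As $E\leq1$, we get
\begin{equation}\label{shift}
\int_0^\infty E_r(\gamma,t')\,dr\leq2\delta+\int_0^\infty E_r(\gamma,t)\,dr .
\end{equation}
Hence the expression in Definition \ref{defpsi} is continuous in $t$. It tends to infinity with $\max t_i$, so it has a minimizer $t$.

Assume that exactly $k\geq1$ of the $t_i$ are positive, and let $\delta$ be the smallest of these. Put $t_i'=\max\{t_i-\delta,0\}$. By \eqref{shift} and minimality, $0\leq2\delta-K\delta k/n$. That is, $k\leq 2n/K$.
\cqd

Given $\gamma$, we fix a minimizer $t$, and admissible partitions $\PP_r$ of least entropy which are piecewise constant in $r$. For $r\geq D$ the partition $\PP_r$ has a single cell. Let $C_r(i)$ be the cell of $\PP_r$ which contains $i$, and define
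\[c_i=Kt_i+\int_0^\infty\Big[1-(1+q)\,p(C_r(i))^q+q\sum_{C\in\PP_r}p(C)^{1+q}\Big]dr .\]
The integrand vanishes for $r\geq D$, and its average over $i$ is $E(\PP_r)$. Therefore
\begin{equation}\label{meanc}
\frac1n\sum_ic_i=\Psi(\gamma).
\end{equation}
For $a\geq0$ and $b>0$ let
\[\Gamma(a,b)=a^{1+q}-(1+q)\,b^q a+q\,b^{1+q}.\]
This is the difference between the convex function $a\mapsto a^{1+q}$ and its tangent line at $b$, so $\Gamma\geq0$.

\begin{lemma}\label{compare}
Let $\gamma'=(y_l)_{l\in\Z_{n'}}$ be any cycle, and let $\iota:\Z_{n'}\to\Z_n$ be any map. For $C\subset\Z_n$ put $p'(C)=\#\iota^{-1}(C)/n'$. Then
\[\Psi(\gamma')\leq\frac1{n'}\sum_l\big(c_{\iota(l)}+K\,d(y_l,x_{\iota(l)})\big)-\int_0^\infty\sum_{C\in\PP_r}\Gamma\big(p'(C),p(C)\big)\,dr .\]
\end{lemma}

\noindent{\bf Proof:}
Give $\gamma'$ the heights $t'_l=t_{\iota(l)}+d(y_l,x_{\iota(l)})$. By the triangle inequality, the non-empty sets $\iota^{-1}(C)$, $C\in\PP_r$, form a partition admissible for $(\gamma',t',r)$. Its entropy is
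\[1-\sum_Cp'(C)^{1+q}=1-(1+q)\sum_Cp(C)^qp'(C)+q\sum_Cp(C)^{1+q}-\sum_C\Gamma\big(p'(C),p(C)\big).\]
The sum of the first three terms on the right is the average over $l$ of the integrand which defines $c_{\iota(l)}$. Now integrate in $r$ and add $\frac K{n'}\sum_lt'_l$.
\cqd

\begin{corollary}\label{support}
(a) For each cycle $\gamma$ there is a $K$-Lipschitz function $\phi:X\to\R$ such that $\Psi(\gamma')\leq\av{\phi}{\gamma'}$ for every cycle $\gamma'$, with equality for $\gamma'=\gamma$.

(b) For each $n$, the function $\Psi$ is continuous on the space $X^n$ of cycles of length $n$.
\end{corollary}

\noindent{\bf Proof:}
(a) Take $\phi(x)=\min_i\{c_i+Kd(x,x_i)\}$. Apply Lemma \ref{compare} with $\iota(l)$ an index which realizes the minimum at $y_l$. This gives $\Psi(\gamma')\leq\av{\phi}{\gamma'}$. Since $\phi(x_i)\leq c_i$, equation \eqref{meanc} gives $\av{\phi}{\gamma}\leq\Psi(\gamma)$.

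(b) Taking $\iota$ to be the identity, we get $\Psi(\gamma')\leq\Psi(\gamma)+K\max_id(x_i,y_i)$. The roles of $\gamma$ and $\gamma'$ can be exchanged.
\cqd

Given distinct $j,k\in\Z_n$, \emph{cutting} $\gamma$ at $(j,k)$ produces the two cycles
\[\gamma'=(x_j,x_{j+1},\dots,x_{k-1}),\qquad\gamma''=(x_k,x_{k+1},\dots,x_{j-1}).\]
Their lengths $n'$ and $n''$ are positive and add up to $n$. The next result is the main estimate of the paper.

\begin{proposition}\label{cut}
Every cycle $\gamma$ of length $n>N$ can be cut at some pair $(j,k)$ in such a way that
\[n'\Psi(\gamma')+n''\Psi(\gamma'')\leq n\Psi(\gamma)-\frac{N}{128\,e\log N}\;d(x_j,x_k).\]
\end{proposition}

\noindent{\bf Proof:}
We call two indices \emph{distant} if their cyclic distance in $\Z_n$ is at least $n/8$. Choose a distant pair $(j,k)$ for which $\rho=d(x_j,x_k)$ is smallest. Let $I'=\{j,\dots,k-1\}$ and $I''=\Z_n\setminus I'$. Exchanging $j$ and $k$ if necessary, we have $n/8\leq n'\leq n/2$.

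We apply Lemma \ref{compare} to $\gamma'$ and to $\gamma''$, with $\iota$ the inclusion of $I'$ and of $I''$. We keep the last term only for $\gamma'$, for which $p'(C)=\#(C\cap I')/n'$. Adding the two inequalities and using \eqref{meanc}, we obtain
\begin{equation}\label{deficit}
n'\Psi(\gamma')+n''\Psi(\gamma'')\leq n\Psi(\gamma)-n'\int_0^\infty\sum_{C\in\PP_r}\Gamma\big(p'(C),p(C)\big)\,dr .
\end{equation}

\medskip
{\it Claim:} If $0<r<\rho$, then $\displaystyle\sum_{C\in\PP_r}\Gamma\big(p'(C),p(C)\big)\geq\frac q{16}\,n^{-q}$.
\medskip

Let $Z$ be the set of indices which are distant from every index of $I'$. On each side of the arc $I'$, fewer than $n/8$ indices of $I''$ fail to be in $Z$. Hence $\#Z\geq n/2-n/4=n/4$. By the choice of $\rho$, we have $d(x_i,x_l)\geq\rho$ for $i\in Z$ and $l\in I'$.

Let $\mathcal C$ be the family of cells of $\PP_r$ which contain an index of $Z$ of height zero. As $r<\rho$, no such cell contains an index of $I'$ of height zero. Lemma \ref{heights} therefore gives
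\[\sum_{C\in\mathcal C}p(C)\geq\frac14-\frac2K,\qquad\sum_{C\in\mathcal C}p'(C)\leq\frac{2n/K}{n/8}=\frac{16}K .\]
It follows that
\begin{equation}\label{eighth}
\sum_{C\in\mathcal C}\big(p(C)-2p'(C)\big)\geq\frac14-\frac{34}K\geq\frac18 .
\end{equation}

Next we check that
\begin{equation}\label{gamma}
\Gamma(a,b)\geq\frac q2\,n^{-q}(b-2a)\qquad\text{for }a\geq0,\ b\geq 1/n .
\end{equation}
This is obvious if $b\leq2a$. If $b>2a$, the second derivative of $s\mapsto s^{1+q}$ is at least $q\,b^{q-1}$ on $(a,b)$, because $q<1$. So
\[\Gamma(a,b)\geq\frac q2\,b^{q-1}(b-a)^2\geq\frac q2\,b^q(b-2a),\]
and \eqref{gamma} follows. Every cell has $p(C)\geq1/n$, and $\Gamma\geq0$ on the cells outside $\mathcal C$. Thus \eqref{eighth} and \eqref{gamma} prove the claim.

\medskip
By the claim, the term subtracted in \eqref{deficit} is at least
\[\frac n8\cdot\rho\cdot\frac q{16}\,n^{-q}=\frac{q\,n^{1-q}}{128}\,\rho .\]
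Finally, $n^{1-q}\geq N^{1-q}=N/e$.
\cqd

\section{Variational Principle for cycles}\label{sec:variational}

From now on $\kappa=3\cdot10^5$, and $\Lip(V)$ is the Lipschitz constant of a function $V$.

\begin{theorem}\label{cycles}
Let $X$ be a bounded complete metric space. Let $W:X\times X\to\R$ be bounded and continuous, and suppose that for some $L>0$
\[|W(x,y)-W(x,y')|\leq L\,d(y,y')\qquad\text{for all }x,y,y'\in X .\]
Then, for each $N\geq3$, there exist a function $V:X\to\R$ with
\[\Lip(V)\leq\kappa L\,\frac{\log N}N\]
and a cycle of length at most $N$ which maximizes $\av{W}{\gamma}+\av{V}{\gamma}$ over all cycles $\gamma$, of all lengths.
\end{theorem}

\noindent{\bf Proof:}
Put
\[w=256\,e\,L\,\frac{\log N}N,\qquad G(\gamma)=\av{W}{\gamma}-w\,\Psi(\gamma).\]

\medskip
{\it First Claim:} The supremum of $G$ over all cycles equals its supremum over the cycles of length at most $N$.
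\medskip

Let $\gamma$ have length $n>N$, and cut it as in Proposition \ref{cut}. The cut replaces the pairs $(x_{k-1},x_k)$ and $(x_{j-1},x_j)$ by $(x_{k-1},x_j)$ and $(x_{j-1},x_k)$, and changes no other pair. Hence
\[n'\av{W}{\gamma'}+n''\av{W}{\gamma''}\geq n\av{W}{\gamma}-2L\,d(x_j,x_k).\]
By the choice of $w$, Proposition \ref{cut} compensates for this loss:
\[n'G(\gamma')+n''G(\gamma'')\geq nG(\gamma).\]
So one of the two shorter cycles has a value of $G$ at least equal to $G(\gamma)$. The claim follows by induction on the length.

\medskip
{\it Second Claim:} There is a $w$-Lipschitz function $U:X\to\R$ such that $G(\gamma)-\av{U}{\gamma}$ attains its supremum over all cycles at a cycle $\gamma^*$ of length at most $N$.
\medskip

If $X$ is compact we take $U=0$, by the first claim and Corollary \ref{support}(b). In general we use an iteration in the style of Borwein and Preiss \cite{BP}. Let $U_0=0$. Given $U_k$, put $G_k(\gamma)=G(\gamma)-\av{U_k}{\gamma}$ and $m_k=\sup G_k$. The first claim applies to $W(x,y)-U_k(x)$, so there is a cycle $\gamma_k$ of length at most $N$ with $G_k(\gamma_k)\geq m_k-4^{-k}$. Define
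\[U_{k+1}(x)=U_k(x)+w\,2^{-k-1}d(x,\gamma_k),\]
where $d(x,\gamma_k)$ is the distance from $x$ to the set of points of $\gamma_k$. As $G_{k+1}(\gamma_k)=G_k(\gamma_k)$, we have $m_{k+1}\geq m_k-4^{-k}$. Therefore
\[w\,2^{-k-1}\av{d(\cdot,\gamma_k)}{\gamma_{k+1}}=G_k(\gamma_{k+1})-G_{k+1}(\gamma_{k+1})\leq m_k-m_{k+1}+4^{-k-1}\leq2\cdot4^{-k}.\]
So every point of $\gamma_{k+1}$ lies within $4N2^{-k}/w$ of $\gamma_k$. These bounds are summable, hence the union of all the $\gamma_k$ is totally bounded. By completeness, a subsequence of cycles of constant length converges to a cycle $\gamma^*$.

The functions $U_k$ converge uniformly to a $w$-Lipschitz function $U$. Thus $G_k$ converges to $G_\infty=G-\av{U}{}$ uniformly over all cycles. Since $G_\infty$ is continuous on cycles of a given length, $G_\infty(\gamma^*)=\lim m_k=\sup G_\infty$. This proves the second claim.

\medskip
Let $\phi$ be the function given by Corollary \ref{support}(a) for $\gamma^*$, and put $V=-w\phi-U$. For every cycle $\gamma$,
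\[\av{W}{\gamma}+\av{V}{\gamma}\leq G(\gamma)-\av{U}{\gamma}\leq G(\gamma^*)-\av{U}{\gamma^*}=\av{W}{\gamma^*}+\av{V}{\gamma^*}.\]
Moreover $\Lip(V)\leq(K+1)w$, and $301\cdot256\,e<\kappa$.
\cqd

\textbf{Remark:} The entropy enters with the sign opposite to the one it has in the pressure. Adding entropy to the energy spreads out the optimal measure. Subtracting it concentrates the optimal measure on a few points.

\section{Subactions and periodic ground states}\label{sec:periodic}

Let $(X,d)$ be a complete metric space of diameter $D<\infty$, and let $T:X\to X$ be continuous. We denote by $\Lip(X)$ the Banach space of Lipschitz functions, with norm $\sup|f|+\Lip(f)$. The set $\mathcal M_T$, the value $m(f)$ and the locked potentials are defined as in the Introduction, with $T$ in place of $\sigma$ and $\alpha=1$. If $\mathcal M_T$ is empty, then $m(f)=-\infty$. A \emph{subaction} for $f$ is a function $u:X\to\R$ such that
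\[f(x)\leq m(f)+u(Tx)-u(x)\qquad\text{for all }x\in X.\]
The shift on $\ber$, with potentials in $H_\alpha$, is the case $X=\ber$ with the metric $d^\alpha$.

The next lemma is known for compact $X$ (see \cite{YH}, \cite{BZ}). We include the short proof.

\begin{lemma}\label{robust}
For each periodic orbit $O$ there is a constant $C_O$ such that, for all $g\in\Lip(X)$ and $\mu\in\mathcal M_T$,
\[\Big|\int g\,d\mu-\int g\,d\mu_O\Big|\leq C_O\Lip(g)\int d(x,O)\,d\mu(x).\]
In particular, the potentials locked at $O$ form an open set, and each of them has $\mu_O$ as its only ground state.
\end{lemma}

\noindent{\bf Proof:}
Let $n$ be the period, and let $\pi:X\to O$ be a Borel map which assigns to each point a nearest point of $O$. By continuity of $T$, there is $r>0$ such that $\pi(Tx)=T(\pi x)$ whenever $d(x,O)<r$.

Put $\bar g=\int g\,d\mu_O$. Summing $g-\bar g$ along the orbit, we find $v:O\to\R$ with $g-\bar g=v\circ T-v$ on $O$ and $|v|\leq nD\Lip(g)$. Then
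\[g(x)-\bar g-v(\pi Tx)+v(\pi x)=\big[g(x)-g(\pi x)\big]+\big[v(T\pi x)-v(\pi Tx)\big].\]
The right side is bounded in absolute value by $(1+2nD/r)\Lip(g)\,d(x,O)$. Integration against $\mu$ gives the inequality.

If $f$ is locked at $O$ with constant $\eta$, and $C_O\Lip(g)\leq\eta/2$, then $f+g$ is locked at $O$ with constant $\eta/2$. A ground state of a potential locked at $O$ gives full mass to $O$, so it is $\mu_O$.
\cqd

\begin{proposition}\label{closing}
Let $f\in\Lip(X)$, $L>0$, $N\geq3$ and $\varepsilon=2\kappa L\log N/N$. Suppose that $f+V$ has an $L$-Lipschitz subaction whenever $\Lip(V)\leq\varepsilon$. Then there is $B$ with $\Lip(B)\leq2\varepsilon$ such that $f+B$ is locked at an orbit of period at most $N$.
\end{proposition}

\noindent{\bf Proof:}
We apply Theorem \ref{cycles} to
\[W(x,y)=f(x)-2L\,d(Tx,y),\]
which is $2L$-Lipschitz in $y$. We obtain $V$ with $\Lip(V)\leq\varepsilon$ and a maximizing cycle $\gamma=(x_i)$ of length $n\leq N$. Put
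\[g=f+V,\qquad \Lambda=\av{W}{\gamma}+\av{V}{\gamma},\qquad J=\frac1n\sum_id(Tx_i,x_{i+1}),\]
so that $\Lambda=\av{g}{\gamma}-2LJ$.

Compare $\gamma$ with the cycle $(x,Tx,\dots,T^{k-1}x)$, which has at most one jump. We get
\begin{equation}\label{segments}
\frac1k\sum_{i=0}^{k-1}g(T^ix)-\frac{2LD}k\leq\Lambda\qquad\text{for all }x\in X,\ k\geq1 .
\end{equation}
Integrating against invariant probabilities and letting $k\to\infty$, we conclude that $m(g)\leq\Lambda$.

On the other hand, if $u$ is an $L$-Lipschitz subaction for $g$, then
\[\av{g}{\gamma}\leq m(g)+\frac1n\sum_i\big(u(Tx_i)-u(x_{i+1})\big)\leq m(g)+LJ .\]
Hence $m(g)\leq\Lambda\leq m(g)-LJ$. So $J=0$, which means that $\gamma$ runs along a periodic orbit $O$ of period at most $N$. Moreover $\int g\,d\mu_O=\Lambda=m(g)$. The function $B=V-\varepsilon\,d(\cdot,O)$ has the required properties.
\cqd

\begin{theorem}\label{general}
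Let $T$ be a continuous map of a bounded complete metric space $X$. The potentials which have a Lipschitz subaction and are not locked at a periodic orbit form a meagre subset of $\Lip(X)$.

In particular, if every Lipschitz potential has a Lipschitz subaction, then the locked potentials form an open and dense subset of $\Lip(X)$.
\end{theorem}

\noindent{\bf Proof:}
We may assume that $\mathcal M_T$ is not empty, since otherwise there are no subactions. Then $m$ is finite and continuous. Fix a point $x_*\in X$. For $L\in\N$, let $S_L$ be the set of potentials which have an $L$-Lipschitz subaction.

The set $S_L$ is closed. Indeed, let $f_k\to f$, and let $u_k$ be $L$-Lipschitz subactions for $f_k$ with $u_k(x_*)=0$. Then $\limsup_ku_k$ is an $L$-Lipschitz subaction for $f$.

Suppose that $S_L$ contains a ball with center $f$, and take $N$ large in Proposition \ref{closing}. Then the ball contains $f+V-V(x_*)$ for every $V$ with $\Lip(V)\leq2\varepsilon$. Adding a constant to a potential affects neither its subactions nor the locking condition. So Proposition \ref{closing} applies, and the ball contains a locked potential.

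By Lemma \ref{robust}, the set of potentials in $S_L$ which are not locked is closed. We have just seen that it has empty interior. The union over $L$ is therefore meagre. The last statement follows from Baire's theorem.
\cqd

\textbf{Remark:} The hypothesis of the last statement is usually called the Ma\~n\'e lemma. In \cite{Con}, \cite{HLMXZ} and \cite{LZ} it is used together with closing and shadowing properties. Theorem \ref{general} shows that it is sufficient on its own. In the opposite direction, if $T$ has no periodic orbit, then a generic Lipschitz potential has no Lipschitz subaction.

\bigskip

We return to the shift on $\ber=M^{\N}$. For a word $a\in M^n$ we denote by $ax$ its concatenation with $x\in\ber$, and $S_nA=\sum_{k=0}^{n-1}A\circ\sigma^k$. The following construction is standard (see \cite{CLT}), and it does not need compactness. Put $c_\alpha=1/(2^\alpha-1)$.

\begin{lemma}\label{mane}
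Every $A\in H_\alpha$ has a subaction $u$ with $|u|_\alpha\leq c_\alpha|A|_\alpha$. If $A$ depends only on $(x_1,x_2)$, then $u$ can be taken to depend only on $x_1$.
\end{lemma}

\noindent{\bf Proof:}
Define
\[u(x)=\sup_{n\geq0}\ \sup_{a\in M^n}\big(S_nA(ax)-n\,m(A)\big).\]
For $a\in M^n$ and $0\leq k<n$ we have $d(\sigma^k(ax),\sigma^k(ay))=2^{k-n}d(x,y)$. Hence
\[|S_nA(ax)-S_nA(ay)|\leq c_\alpha|A|_\alpha\,d(x,y)^\alpha .\]
For the periodic point $y=aaa\cdots$ we have $S_nA(ay)\leq n\,m(A)$. So $u$ is finite, and $|u|_\alpha\leq c_\alpha|A|_\alpha$. In the supremum which defines $u(\sigma x)$, keep only the words ending in $x_1$. This gives $u(\sigma x)\geq u(x)+A(x)-m(A)$. The last assertion is clear from the formula.
\cqd

\begin{theorem}[Periodic ground states]\label{main}
Let $M$ be a bounded complete metric space and $0<\alpha\leq1$.

(a) If $|A|_\alpha\leq1$ and $N\geq3$, there is $B\in H_\alpha$ with
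\[|B|_\alpha\leq\frac{8\kappa}{2^\alpha-1}\cdot\frac{\log N}N\]
such that $A+B$ is locked at a periodic orbit of period at most $N$.

(b) The locked potentials form an open and dense subset of $H_\alpha$. Each of them has a unique ground state, which is periodic and does not change under small perturbations of the potential.
\end{theorem}

\noindent{\bf Proof:}
(a) The space $(\ber,d^\alpha)$ is bounded and complete. Put $L=2c_\alpha$ and $\varepsilon=4\kappa c_\alpha\log N/N$. If $\varepsilon\leq1$, Lemma \ref{mane} shows that the hypothesis of Proposition \ref{closing} holds, and we get $B$ with $|B|_\alpha\leq2\varepsilon$. If $\varepsilon>1$, we take $B=-A-d(\cdot,o)^\alpha$, where $o$ is a fixed point of $\sigma$. Then $|B|_\alpha\leq2<2\varepsilon$.

(b) This follows from Theorem \ref{general} and Lemmas \ref{robust} and \ref{mane}.
\cqd

\textbf{Remark:} Completeness cannot be dropped. The potential $-d(x,1^\infty)^\alpha$ on $[0,1]^{\N}$ is locked at the fixed point $1^\infty=(1,1,\dots)$. Consider its restriction to $[0,1)^{\N}$. Any nearby potential extends to $[0,1]^{\N}$ with the same value of $m$, and the extension is locked at $1^\infty$. So none of these potentials has a ground state on $[0,1)^{\N}$.

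\bigskip

In most physical models the potential has the form $A(x_1,x_2)$. In this case we can leave the interaction as it is and change only the external field. We regard functions on $M$ and on $M^2$ as functions of the first coordinates of $x\in\ber$.

\begin{theorem}[External fields]\label{field}
Let $M$ be a bounded complete metric space, and let $A:M\times M\to\R$ be $\alpha$-H\"older, with H\"older constant at most $L>0$ in the second variable. For each $N\geq3$ there is $V:M\to\R$, with $\alpha$-H\"older constant at most $2\kappa L\log N/N$, such that $A(x_1,x_2)+V(x_1)$ is locked at an orbit of period at most $N$.

Consequently, the fields $V$ for which $A(x_1,x_2)+V(x_1)$ is locked form an open and dense subset of the space of $\alpha$-H\"older functions on $M$.
\end{theorem}

\noindent{\bf Proof:}
Write $\delta=d_M^\alpha$, and let $D$ be the diameter of $M$. Theorem \ref{cycles}, applied to $A$ on $(M,\delta)$, gives a function $V_0$. Put $A_0(a,b)=A(a,b)+V_0(a)$, and let $\gamma=(z_i)_{i\in\Z_n}$ be a \emph{shortest} cycle which maximizes $\av{A_0}{\gamma}$. Then $n\leq N$. Let $O\subset\ber$ be the corresponding periodic orbit. Closing up long segments as in \eqref{segments}, we see that $m(A_0)=\av{A_0}{\gamma}$.

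Let $u:M\to\R$ be the subaction of $A_0$ given by Lemma \ref{mane}. The function
\[R(a,b)=m(A_0)+u(b)-u(a)-A_0(a,b)\]
is continuous and non-negative, and it vanishes on each pair $(z_i,z_{i+1})$. If $R(z_j,z_k)=0$ for some $k\neq j+1$, then $(z_k,z_{k+1},\dots,z_j)$ is a shorter maximizing cycle. Therefore $R(z_j,z_k)>0$ for $k\neq j+1$.

Let $\pi:M\to\Z_n$ be a Borel map such that $z_{\pi(a)}$ is a point of $\gamma$ nearest to $a$. Put $\chi(a,b)=0$ if $\pi(b)=\pi(a)+1$, and $\chi(a,b)=1$ otherwise. By continuity of $R$ at the finitely many pairs $(z_j,z_k)$, there is a constant $C$ such that
\[\chi(a,b)\leq C\big(R(a,b)+\delta(a,\gamma)+\delta(b,\gamma)\big).\]
Given $x\in\ber$, compare it with the point $(z_{\pi(x_1)},z_{\pi(x_1)+1},\dots)$ of $O$. The $i$-th coordinate of this point is $z_{\pi(x_i)}$ for all $i$ up to and including the first one with $\chi(x_i,x_{i+1})=1$. Hence
\[d(x,O)^\alpha\leq\sum_{i\geq1}2^{-i\alpha}\big(\delta(x_i,\gamma)+D^\alpha\chi(x_i,x_{i+1})\big).\]
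Thus there is $C'$ such that, for every $\mu\in\mathcal M_\sigma$,
\[\int d(x,O)^\alpha d\mu\leq C'\int\big(R(x_1,x_2)+\delta(x_1,\gamma)\big)\,d\mu .\]

Now take $\eta=\kappa L\log N/N$ and $V=V_0-\eta\,\delta(\cdot,\gamma)$. Then
\[\int\big(A(x_1,x_2)+V(x_1)\big)\,d\mu=m(A_0)-\int\big(R(x_1,x_2)+\eta\,\delta(x_1,\gamma)\big)\,d\mu ,\]
and the right side equals $m(A_0)$ for $\mu=\mu_O$. Together with the previous inequality, this gives \eqref{locked}.

For density, apply the first part to $A(a,b)+V_1(a)$, where $V_1$ is any given field, and take $N$ large. After subtracting a constant, the perturbation is also small in the uniform norm. Openness follows from Lemma \ref{robust}.
\cqd

\section{Zero temperature}\label{sec:zero}

In this section $M$ is compact, and $\nu$ is an a-priori probability on $M$ with full support. The Ruelle operator of $A\in H_\alpha$ is
\[\LL_A\varphi(x)=\int_Me^{A(ax)}\varphi(ax)\,d\nu(a).\]
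We use the following facts from sections 2, 3 and 4 of \cite{LMMS}.

\begin{itemize}
\item[(i)] The operator $\LL_A$ has a positive H\"older eigenfunction $\psi_A$, normalized by $\max\psi_A=1$. Its eigenvalue satisfies $\log\lambda_A=\lim_n\frac1n\log\LL_A^n1(x)$ for every $x$.

\item[(ii)] There is an entropy $h=h^\nu:\mathcal M_\sigma\to[-\infty,0]$ such that $\log\lambda_A=\max_\mu\{h(\mu)+\int A\,d\mu\}$ for all $A\in H_\alpha$. The maximum is attained at the Gibbs state $\mu_A$.

\item[(iii)] As $\beta\to\infty$ we have $\frac1\beta\log\lambda_{\beta A}\to m(A)$. The family $\frac1\beta\log\psi_{\beta A}$ is relatively compact in the uniform topology. Each of its limits $u$ is a \emph{calibrated} subaction, that is, $u(y)=\max_{\sigma x=y}\{A(x)+u(x)-m(A)\}$ for all $y$.
\end{itemize}

The Gibbs states $\mu_{\beta A}$ need not converge as $\beta\to\infty$. This happens for some Lipschitz potentials on two symbols \cite{CH}, and for some smooth nearest-neighbor $XY$ interactions \cite{CR}. By Theorem \ref{main} and the next result, such potentials form a nowhere dense set. Item (a) follows from the uniqueness of the ground state by a standard argument, while item (b) uses the locking.

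\begin{theorem}\label{zero}
Suppose that $A\in H_\alpha$ is locked at $O$.

(a) As $\beta\to\infty$, the Gibbs states $\mu_{\beta A}$ converge to $\mu_O$, and $\frac1\beta\log\psi_{\beta A}$ converges uniformly to a calibrated subaction.

(b) Suppose also that there are $s>0$ and $c\geq1$ such that $c^{-1}r^s\leq\nu(B(a,r))\leq c\,r^s$ for all balls of radius $r\leq1$ in $M$. Then, as $\beta\to\infty$,
\[\log\lambda_{\beta A}=\beta\,m(A)-\frac s\alpha\log\beta+O(1),\qquad h(\mu_{\beta A})=-\frac s\alpha\log\beta+O(1).\]
Moreover, there is $C>0$ such that, for all large $\beta$ and all $g\in H_\alpha$,
\[\frac1{C\beta}\leq m(A)-\int A\,d\mu_{\beta A}\leq\frac C\beta,\qquad\Big|\int g\,d\mu_{\beta A}-\int g\,d\mu_O\Big|\leq\frac{C|g|_\alpha}\beta .\]
\end{theorem}

\noindent{\bf Proof:}
Put
\[\Delta(x)=d(x,O)^\alpha,\qquad Q(\beta)=\log\lambda_{\beta A}-\beta\,m(A),\qquad \omega(\beta)=m(A)-\int A\,d\mu_{\beta A}\geq0 .\]
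By (ii) we have $h(\mu_{\beta A})=Q(\beta)+\beta\,\omega(\beta)$. By \eqref{locked} and Lemma \ref{robust},
\begin{equation}\label{distance}
\Big|\int g\,d\mu_{\beta A}-\int g\,d\mu_O\Big|\leq\frac{C_O}{\eta}\,|g|_\alpha\,\omega(\beta).
\end{equation}

(a) As $h\leq0$, fact (iii) gives $\omega(\beta)\leq-Q(\beta)/\beta\to0$. So $\mu_{\beta A}\to\mu_O$, by \eqref{distance}.

All the limits in (iii) have maximum zero. It is therefore enough to show that two continuous calibrated subactions $u$ and $u'$ differ by a constant. Both subaction inequalities are equalities along $O$, so $u'-u$ takes a constant value $b$ on $O$. Given $x^0\in\ber$, choose successive pre-images $x^1,x^2,\dots$ with
\[u(x^n)=u(x^{n+1})+A(x^{n+1})-m(A).\]
The averages of $A$ along this sequence tend to $m(A)$. Hence its empirical measures tend to $\mu_O$, and the sequence accumulates on $O$. Since $u'$ is a subaction, $(u'-u)(x^n)$ is non-increasing in $n$. Thus $(u'-u)(x^0)\geq b$. Exchanging $u$ and $u'$, we get $u'-u\equiv b$.

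\medskip
(b) {\it Claim:} $\log\lambda_{-t\Delta}=-\frac s\alpha\log t+O(1)$ as $t\to\infty$.
\medskip

Let $F\subset M$ be the finite set of symbols which occur in $O$. Then $\Delta(x)\geq2^{-\alpha}d_M(x_1,F)^\alpha$. By (i) and the upper bound for the measure of balls,
\[\lambda_{-t\Delta}\leq\int_Me^{-t\,2^{-\alpha}d_M(a,F)^\alpha}d\nu(a)\leq\#F\int_0^\infty e^{-y}\,c\,\big(2(y/t)^{1/\alpha}\big)^s\,dy=O(t^{-s/\alpha}).\]
For the lower bound, fix $o\in O$ and let $b\in M^n$ be the word such that $bo\in O$. Put $r=t^{-1/\alpha}$. If every letter of $a\in M^n$ is within $r$ of the corresponding letter of $b$, then $t\,\Delta(\sigma^k(ao))\leq1$ for $0\leq k<n$. Hence $\LL_{-t\Delta}^n1(o)\geq(e^{-1}c^{-1}t^{-s/\alpha})^n$. This proves the claim.

\medskip
By \eqref{locked} and Lemma \ref{robust}, there are constants $0<\eta\leq\eta'$ such that
\[-\eta'\int\Delta\,d\mu\leq\int A\,d\mu-m(A)\leq-\eta\int\Delta\,d\mu\qquad\text{for all }\mu\in\mathcal M_\sigma .\]
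So (ii) gives $\log\lambda_{-\beta\eta'\Delta}\leq Q(\beta)\leq\log\lambda_{-\beta\eta\Delta}$. By the claim, $Q(\beta)=-\frac s\alpha\log\beta+O(1)$.

Using $\mu_{\beta A}$ as a test measure for $\beta'A$ in (ii), we get
\[Q(\beta')\geq Q(\beta)+(\beta-\beta')\,\omega(\beta).\]
The choice $\beta'=\beta/2$ gives $\omega(\beta)\leq C/\beta$. Now take $\beta'=k\beta$, with $k>1$ fixed and so large that $Q(\beta)-Q(k\beta)\geq1$ for all large $\beta$. This gives $\omega(\beta)\geq1/((k-1)\beta)$. The remaining statements follow from $h(\mu_{\beta A})=Q(\beta)+\beta\,\omega(\beta)$ and from \eqref{distance}.
\cqd

For the $XY$ model with Lebesgue a-priori measure we have $s=1$. Thus, for an open and dense set of Lipschitz potentials, the entropy of the Gibbs state at inverse temperature $\beta$ is $-\log\beta+O(1)$.

\section{The bound for the period is optimal}\label{sec:optimal}

It is easy to see that a perturbation of order $1/N$ may be needed. Take $M=\R/\Z$ and $A(x)=-d_M(x_2,x_1+\frac1{2N})^\alpha$. Then $A$ vanishes on an orbit of period $2N$. On an orbit of period $n\leq N$, the sum of $-A$ is at least $(n/2N)^\alpha$, so its average is at least $2^{-\alpha}/N$. We now show that the logarithm in Theorem \ref{main} is also necessary.

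\begin{theorem}\label{sharp}
For each $\alpha\in(0,1]$ and all large $N$, there exist a compact metric space $M$ and a potential $A(x_1,x_2)$ with $|A|_\alpha\leq1$ which have the following property. If $B\in H_\alpha$ and $A+B$ has a ground state supported on an orbit of period at most $N$, then
\[|B|_\alpha\geq\frac1{160}\cdot\frac{\log N}N .\]
\end{theorem}

The example describes a particle which moves on a long circle and pays a small price each time it halves its speed. A short periodic orbit must either move very slowly or make a jump. If it jumps, it gains by halving its speed, because it then jumps half as often.

\bigskip

\noindent{\bf Proof:}
Let $M=\R/N\Z$, with $d_M(a,b)=\min\{\operatorname{dist}(a-b,N\Z),1\}$. Put $\tau=1/(20N)$ and $v_0=1/\lceil\sqrt N\,\rceil$. Define $F_0:\R\to[0,\infty)$ by
\[F_0(v)=\begin{cases}F_0(0)-v,&v<0,\\[2pt]\tau\log\dfrac{v_0+\tau}{v+\tau},&0\leq v\leq v_0,\\[6pt]v-v_0,&v>v_0 .\end{cases}\]
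This function is convex and $1$-Lipschitz. For all $v$ it satisfies
\begin{equation}\label{F}
F_0(v)\geq|v|-v_0,\qquad F_0(v/2)\leq F_0(v)+\tau .
\end{equation}
The second inequality holds on $[0,v_0]$ because $\log2<1$. For $v>v_0$ it follows from $F_0(v/2)\leq\max\{F_0(v_0/2),F_0(v)\}$, and for $v<0$ it is clear. As $10\sqrt N\leq v_0/\tau\leq20\sqrt N$, we also have
\[\frac{\log N}{40N}\leq F_0(0)=O\Big(\frac{\log N}N\Big).\]

Let $F=\min\{F_0,1/2\}$ on $(-N/2,N/2]$. Since $F(v)=1/2$ for $|v|\geq1$, this defines a $1$-Lipschitz function on $M$. Put $A(x)=-F(x_2-x_1)$. The diameter of $\ber$ is $1$, so $|A|_\alpha\leq4$. We will prove that every $B$ as in the statement has $|B|_\alpha\geq F_0(0)$. The theorem then follows on dividing $A$ by $4$.

Suppose that $\varepsilon=|B|_\alpha<F_0(0)$. For a cycle $\gamma$ in $M$, denote by $\mu_\gamma$ the corresponding periodic probability on $\ber$. Assume that $\mu_\gamma$ is a ground state of $A+B$, where $\gamma=(z_i)$ has length $n\leq N$. Let $v_i\in(-N/2,N/2]$ represent $z_{i+1}-z_i$, and let $\bar F=\frac1n\sum_iF(v_i)$. The potential $A$ vanishes on the periodic orbit with constant step $v_0$, and the oscillation of $B$ is at most $\varepsilon$. Therefore
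\begin{equation}\label{small}
\bar F\leq\varepsilon<F_0(0).
\end{equation}

Call the step $v_i$ \emph{short} if $F(v_i)<1/2$, and \emph{long} otherwise. A short step has $F(v_i)=F_0(v_i)$ and $|v_i|<1$. If all the steps were short, then $\sum v_i$ would be a multiple of $N$ of absolute value less than $N$, hence zero. Convexity would give $\bar F\geq F_0(0)$, against \eqref{small}. So at least one step is long.

We build a cycle $\gamma^*$ of length $2n$ by inserting one point between $z_i$ and $z_{i+1}$. We insert $z_i+v_i/2$ if the step is short, and $z_i$ itself if the step is long. By \eqref{F}, a short step is replaced by two steps whose total cost is at most $2F(v_i)+2\tau$. A long step is replaced by two steps whose total cost is $F(0)+\frac12\leq2F(v_i)-\frac14$, for large $N$. Dividing by $2n$, we get
\begin{equation}\label{gain}
\int A\,d\mu_{\gamma^*}-\int A\,d\mu_\gamma\geq\frac1{8n}-\tau\geq\frac3{40N}.
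\end{equation}

It remains to see that $B$ cannot offset this gain. Let $\ell=\frac1n\sum_id_M(z_i,z_{i+1})$. By \eqref{F} and \eqref{small}, for large $N$,
\[\ell\leq v_0+2\bar F\leq2/\sqrt N .\]
Put $b(a)=B(a,a,a,\dots)$. The $\mu_\gamma$-average of the distance from $x$ to $(x_1,x_1,\dots)$ is at most $\sum_{k\geq1}2^{-k}(k-1)\,\ell=\ell$. By Jensen's inequality,
\[\Big|\int B\,d\mu_\gamma-\av{b}{\gamma}\Big|\leq\varepsilon\,\ell^\alpha .\]
The same bound holds for $\gamma^*$, whose mean step is $\ell/2$. Each inserted point is within $d_M(z_i,z_{i+1})$ of $z_i$, so also $|\av{b}{\gamma^*}-\av{b}{\gamma}|\leq\varepsilon\,\ell^\alpha$. Altogether,
\[\Big|\int B\,d\mu_{\gamma^*}-\int B\,d\mu_\gamma\Big|\leq3\,\varepsilon\,\ell^\alpha=O\Big(\frac{\log N}{N^{1+\alpha/2}}\Big).\]
For large $N$ this is smaller than the right side of \eqref{gain}. So $\mu_\gamma$ is not a ground state of $A+B$, which is a contradiction.
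\cqd

\textbf{Remark:} The space $M$ in Theorem \ref{sharp} depends on $N$. Together with Theorem \ref{main}, it shows that $\log N/N$ is the exact order of the best bound valid for all state spaces. For the standard circle the best order lies between $1/N$ and $\log N/N$, and we do not know whether the logarithm is needed there.

\end{document}
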